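\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem{prob}[prop]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\op}{{\rm op}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Einstein metrics on connected sums of products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C25; Secondary: 53E20, 58J05}
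\keywords{Einstein metric, Ricci flow, connected sum, intersection of quadrics}

\begin{abstract}
We prove that for every odd $m$ and every $d\ge0$, the connected sum of $m$ copies of $\Sph^n\times\Sph^{n+d}$ carries an Einstein metric of positive scalar curvature if $n$ is large enough.
\end{abstract}

\maketitle

\section{Introduction}

Einstein metrics of positive scalar curvature are the simplest shrinking solutions of the Ricci flow, and it is a basic problem to decide which closed manifolds carry one \cite{Be}. In dimension at least five, every known obstruction is already an obstruction to positive Ricci curvature. Sha and Yang proved that all connected sums $\#_m(\Sph^a\times\Sph^b)$ with $a,b\ge2$ admit positive Ricci curvature \cite{SY}, so these manifolds are natural test cases. For the higher dimensional analogues of the surface of genus $m$, the question reads as follows.

\begin{prob}\label{problem}
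Is there an Einstein metric on $\#_m(\Sph^n\times\Sph^n)$ for some $m\ge2$ and $n\ge3$? Can $m$ be arbitrarily large?
\end{prob}

The closest results come from Sasakian geometry, which gives Einstein metrics on $\#_m(\Sph^2\times\Sph^3)$ for every $m$ and on various connected sums in higher odd dimensions \cite{Ko,BG}. In another direction, B\"ohm found inhomogeneous Einstein metrics on spheres and products of spheres by solving ordinary differential equations \cite{Bo}; see \cite{NW,Wa,Si,CR} for recent progress of this kind. The manifolds in Problem \ref{problem} have even dimension and $b_2=0$, so they are neither Sasakian nor K\"ahler. They are rationally hyperbolic, so they have no metric which is homogeneous or of cohomogeneity one \cite{GH}. As far as we know, no Einstein metric had been found on any of them.

Our metrics live on the following real algebraic manifolds.

\begin{defi}\label{def-Z}
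Let $m\ge3$ be odd, $q\ge1$, $r=mq$ and $\zeta=\exp(2\pi\sqrt{-1}/m)$. For $y=(y_1,\dots,y_m)\in(\R^q)^m=\R^r$ and $z\in\CC^p$, put
$$F(y)=\sum_{j=1}^m\zeta^j|y_j|^2,\qquad z\cdot z=\sum_{k=1}^pz_k^2.$$
For $t>0$, define
$$Z^p_t=\{(y,z)\in\R^r\times\CC^p~|~|y|^2+|z|^2=1,~tF(y)+z\cdot z=0\},$$
and let $\bar g$ be the induced metric. Let $\Gamma$ be the compact group of isometries generated by $O(q)^m\times O(p)$ and the maps
$$(y_j,z)\mapsto(y_{j-1},\zeta^{1/2}z),\qquad (y_j,z)\mapsto(y_{-j},\bar z),$$
where the indices are taken modulo $m$.
\end{defi}

The dimension of $Z_t^p$ is $\nu=r+2p-3$. In this paper, we answer both questions in Problem \ref{problem} affirmatively.

\begin{theo}\label{main}
For every odd $m\ge1$ and every $d\ge0$, there is an $n_0$ such that $\#_m(\Sph^n\times\Sph^{n+d})$ admits an Einstein metric of positive scalar curvature for all $n\ge n_0$.
\end{theo}

The diffeomorphism type of $Z_t^p$ is known (cf. Theorem \ref{topology}). Hence Theorem \ref{main} is a consequence of

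\begin{theo}\label{main-2}
Fix $m$ and $q$ as in Definition \ref{def-Z}. There is a constant $C$ such that for every sufficiently large $p$, there are a number $t$ with $|t-1|\le C/p$ and a $\Gamma$-invariant metric $g$ on $Z_t^p$ satisfying
$$\Ric(g)=2p\,g,\qquad \Big(1-\frac Cp\Big)\bar g\le g\le\Big(1+\frac Cp\Big)\bar g,\qquad|\sec(g)|\le C.$$
\end{theo}

These metrics have large volume, however many summands there are.

\begin{theo}\label{volume}
Rescale the metrics constructed for Theorem \ref{main-2} to metrics $g'$ with $\Ric(g')=(\nu-1)g'$. Then
$$\lim_{p\to\infty}\frac{\vol(Z^p_t,g')}{\vol(\Sph^\nu(1))}=\frac2{\rm e}.$$
\end{theo}

Our construction has a parallel in the work of Deng and Zhu on steady Ricci solitons \cite[Section 3]{DZ} (also see \cite{Br}). Where the gradient of the potential is large compared with the curvature scale, the metrics on its level sets move almost by the Ricci flow. Deng and Zhu use this to recover a compact ancient solution from a soliton. We go in the opposite direction. For an Einstein metric with a group action, the function $-\log\vol({\rm orbit})$ takes the place of the potential, and its gradient is large when the orbits have large dimension. So the orbits should move almost by the normalized Ricci flow. The manifold $(Z^p_t,\bar g)$ is swept out by such ancient solutions, all issuing from one Stiefel manifold (cf. Remark \ref{flow}), and the linearized Einstein equation becomes a transport equation along them.

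Large dimensions were used to relate the Einstein equation to the Ricci flow by Perelman \cite[Section 6]{Pe}, and formal expansions in the inverse dimension are familiar in general relativity \cite{EST,ES}. Solving the Einstein equation modulo finitely many obstructions is a standard device in gluing problems, see for example \cite{Bi}.

In Section 3, we compute the transport equation and its obstruction, which is a multiple of $t(t^2-1)$. In Section 4, we construct approximate solutions of arbitrary order in $1/p$, and we bound the inverse of the linearized operator by a fixed power of $p$. Theorem \ref{main-2} is proved in Section 5, and Theorems \ref{main} and \ref{volume} in Section 6.

\section{Previous results}

We first collect the known facts that we use. The following theorem is due to G\'omez Guti\'errez and L\'opez de Medrano \cite{GL}, and extends \cite{LM}.

\begin{theo}\label{topology}
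Let $m=2\ell+1\ge3$ and $p\ge4$. Let $n_1,\dots,n_m$ be positive integers with sum $r$, and put $d_j=n_j+\dots+n_{j+\ell-1}$, with indices modulo $m$. Then the set of unit vectors $(y_1,\dots,y_m,z)\in\R^{n_1}\times\dots\times\R^{n_m}\times\CC^p$ with $\sum_j\zeta^j|y_j|^2+z\cdot z=0$ is diffeomorphic to
$$\#_{j=1}^m\big(\Sph^{d_j+p-1}\times\Sph^{r-d_j+p-2}\big).$$
\end{theo}

We identify vector fields with $1$-forms by the metric in use. For a symmetric $2$-tensor $h$, let
$$\beta(h)={\rm div}\,h-\tfrac12d\,\tr\,h,\qquad\Delta_Lh=\Delta h+2\Rm(h)-\Ric\circ h-h\circ\Ric,$$
where the sign is such that $\Rm(g)=\Ric$. Then (cf. \cite{Be})
\begin{align}\label{bianchi}
\beta(g)=\beta(\Ric)=0,\qquad\beta(L_Vg)=\Delta V+\Ric(V).
\end{align}
Given a background metric $\hat g$, the DeTurck vector field $W(g)$ is the $g$-trace of $\nabla^g-\nabla^{\hat g}$. By \cite{De} and \cite[Lemma 2.1]{Sh},
\begin{align}\label{deturck}
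-2\Ric(g)+L_{W(g)}g={}&g^{ab}\nabla_a\nabla_bg+g^{-1}*g*\Rm\\
&+g^{-1}*g^{-1}*\nabla g*\nabla g.\notag
\end{align}
Here $\nabla$ and $\Rm$ belong to $\hat g$, and the contractions are the same in all dimensions. At $g=\hat g$, the linearization of $W$ is $\beta$ and that of (\ref{deturck}) is $\Delta_L$.

Let $\cH=\Delta-x\cdot\nabla$ on $\R^r$. Its eigenfunctions with eigenvalue $-j$ are the Hermite polynomials of degree $j$, and they are complete in the Gaussian $L^2$-space. Pairing with them gives

\begin{lem}\label{hermite}
Suppose that $f$ has polynomial growth and $(\cH+j)f=P$, where $j$ is an integer and $P$ is a polynomial. Then $P$ is orthogonal to the Hermite polynomials of degree $j$. If $P=0$, then $f$ is such a polynomial, and $f=0$ when $j<0$.
\end{lem}

We write $|h|$ for the usual tensor norm and $\|h\|_j=\sum_{i\le j}\sup|\nabla^ih|$. We need Bernstein's estimate with constants independent of the dimension, so we include the proof.

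\begin{lem}\label{bernstein}
Let $h$ be a smooth tensor on a closed manifold $(M,\hat g)$, and let $g$ be a metric with $g\le2\hat g$. Suppose that for constants $B\ge1$ and $\eta\ge0$,
$$|g^{ab}\nabla_a\nabla_b\nabla^sh|\le B\Big(\eta+\sum_{i\le s+1}|\nabla^ih|\Big),\quad 0\le s\le j.$$
Then $\|h\|_j\le C(j)B^j(\|h\|_0+\eta)$, where $C(j)$ depends only on $j$.
\end{lem}

\begin{proof}
Let $f_s=|\nabla^sh|^2$. By the Cauchy inequality, there is a $c=c(j)\ge1$ such that
$$g^{ab}\nabla_a\nabla_bf_s\ge\tfrac12f_{s+1}-cB^2\Big(\eta^2+\sum_{i\le s}f_i\Big).$$
Put $\delta=(8cB^2)^{-1}$ and $\Psi=\sum_{s\le j}\delta^sf_s$. At a maximum point of $\Psi$,
$$0\ge\frac{\Psi-f_0}{2\delta}-2cB^2(\eta^2+\Psi).$$
Hence $\max\Psi\le2\|h\|_0^2+\eta^2$.
\end{proof}

\section{The limit equation along level sets}

From now on, $m$ and $q$ are fixed, $t\in I=[\frac12,\frac32]$, $p>r+30$ and
$$\ep=\frac1{2p}.$$
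We write $Z$ or $Z^p$ for $Z^p_t$. All estimates are uniform in $t\in I$.

Let $X=(y,z)$, and write the real and imaginary parts of $tF(y)+z\cdot z$ as $\langle A_\alpha X,X\rangle$, $\alpha=1,2$. We regard $F=(F_1,F_2)$ and $\zeta^j=\gamma_j=(\gamma_{j1},\gamma_{j2})$ as vectors in $\R^2$. The symmetric matrix $A_\alpha$ acts by $t\gamma_{j\alpha}$ on $y_j$ and by $\sigma_\alpha$ on each coordinate line of $\CC^p$, where
$$\sigma_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\sigma_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
In particular, this matrix is traceless. On $Z$, put
\begin{align}\label{gram}
G_{\alpha\beta}=\langle A_\alpha X,A_\beta X\rangle=(1-|y|^2)\delta_{\alpha\beta}+t^2\sum_j\gamma_{j\alpha}\gamma_{j\beta}|y_j|^2.
\end{align}
The matrix $G$ is positive definite. Indeed, if $|y|=1$, then $F(y)=0$, so at least two $y_j$ are nonzero, and no two $\gamma_j$ are parallel since $m$ is odd. Thus $Z$ is smooth, with normal space spanned by $X,A_1X,A_2X$.

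We also denote by $A_\alpha$ the tensor $\langle A_\alpha\cdot,\cdot\rangle$ on $Z$, and we put $A^\alpha=G^{\alpha\beta}A_\beta$. The second fundamental form of $Z$ in Euclidean space is
\begin{align}\label{second}
{\rm II}(v,v')=-\bar g(v,v')X-A^\alpha(v,v')A_\alpha X.
\end{align}
By the Gauss equation, with traces and compositions taken on $TZ$,
\begin{align}
\Rm(h)&=(\tr\,h)\bar g-h+\langle h,A_\alpha\rangle A^\alpha-A_\alpha\circ h\circ A^\alpha,\label{gauss-1}\\
\Ric(\bar g)&=(\nu-1)\bar g+(\tr A_\alpha)A^\alpha-A_\alpha\circ A^\alpha.\label{gauss-2}
\end{align}

Write $z=\xi_1+\sqrt{-1}\xi_2$ with $\xi_a\in\R^p$. On $Z$, the matrix $S=(\langle\xi_a,\xi_b\rangle)$ is
\begin{align}\label{S}
S(y)=\tfrac12\big((1-|y|^2){\rm Id}-tF_\alpha(y)\sigma_\alpha\big).
\end{align}
Hence the level sets $\Sigma_y$ of the map $y$ are the $O(p)$-orbits, and the orbit space is the star-shaped domain
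$$D=\{y\in\R^r~|~|y|^2+t|F(y)|\le1\}.$$
Let $y^1,\dots,y^r$ be the coordinates of $\R^r$, and let $\cN=\sum_iy^i\partial_i$.

\begin{rem}\label{flow}
For $y$ in the interior of $D$, the orbit $\Sigma_y$ is a Stiefel manifold. In all but one of its $2p-3$ directions, its metric is represented by $S(y)$ and its Ricci tensor by $p\,{\rm Id}+O(1)$. By (\ref{S}), $\cN S=2S-{\rm Id}$. Thus along each ray, the level sets solve the normalized Ricci flow $\partial_\tau g=2g-2\ep\Ric$ to leading order. This explains the choice of $Z$. The proofs use the linearized form of this fact, which is Lemma \ref{transport}.
\end{rem}

The next lemma describes how invariant quantities depend on $p$.

\begin{lem}\label{reduction}
Let $g$ be an $O(p)$-invariant metric on $Z^p$, and let $h$ be an $O(p)$-invariant tensor.
\begin{enumerate}
\item[(1)] $Z^{30}$ and $Z^{31}$ are totally geodesic in $(Z^p,g)$. Any point of $Z^p$, together with any $14$ tangent vectors there, can be moved into $Z^{30}$ by $O(p)$.
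\item[(2)] The restrictions to $Z^{30}$ of $\ep\Ric(g)$, $\ep\Delta_gh$, $\ep\Rm_g(h)$ and $\ep\beta_g(h)$ have the form $P_0+\ep P_1$. Here $P_0,P_1$ are smooth differential expressions in $g|_{Z^{31}}$ and $h|_{Z^{31}}$ which do not depend on $p$.
\end{enumerate}
\end{lem}

\begin{proof}
The submanifold $Z^k$ is the fixed point set of $O(p-k)$. A point and $14$ tangent vectors involve $30$ vectors of $\R^p$. This gives (1).

Along $Z^{30}$, the bundle $TZ^p$ is the sum of $TZ^{30}$ and $p-30$ coordinate lines of $\CC^p$. These summands are $g$-orthogonal, as one sees by changing signs of coordinates, and the lines are permuted by $O(p-30)$. Each quantity in (2) is $\ep$ times one trace of an invariant tensor whose restriction to $Z^{31}$ is computed intrinsically. That trace is the trace over $TZ^{30}$ plus $p-30$ times the trace over the $31$st line.
\end{proof}

We call a tensor on $Z$ \emph{admissible} if it is given, by a formula independent of $p$, as a finite sum of tensor products of
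\begin{align}\label{generators}
dy^i,\qquad\sum_k\xi_a^k\,d\xi_b^k,\qquad\sum_kd\xi_a^k\otimes d\xi_b^k.
\end{align}
The slots may be in any order, and the coefficients are smooth functions of $(y,t)\in\R^r\times I$. A vector field is admissible if its $\bar g$-dual is. Clearly $\bar g$, $A_\alpha$ and $A^\alpha$ are admissible.

\begin{lem}\label{closure}
With respect to $\bar g$, the covariant derivative of an admissible tensor is admissible, and so is the contraction of one slot of an admissible tensor with one slot of another. A trace of an admissible tensor has the form $H_0+pH_1$ with $H_0,H_1$ admissible. Moreover, if $g=\bar g+\sum_{j=1}^K\ep^jh_j$ with $h_j$ admissible, then the Taylor coefficients in $\ep$ of $\ep\Ric(g)|_{Z^{30}}$ are admissible.
\end{lem}

\begin{proof}
The Euclidean derivatives and contractions of the tensors (\ref{generators}) are expressed by the same tensors and the functions (\ref{S}). The only exception is the trace of $\sum_kd\xi_a^k\otimes d\xi_b^k$, which is $p\delta_{ab}$. To pass to $Z$, we add terms in which $X$ or $A_\alpha X$ is inserted in some slots, with coefficients built from $G^{-1}$, $\bar g$ and $A^\alpha$. These terms are admissible.

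For the last statement, expand the $(1,3)$-curvature tensor of $g$ in powers of $g-\bar g$. Each term is obtained from admissible tensors by the first two operations. The Ricci tensor requires one trace.
\end{proof}

Let $\theta=\langle\xi_1,d\xi_2\rangle-\langle\xi_2,d\xi_1\rangle$. By (\ref{S}), each $\langle\xi_a,d\xi_b\rangle$ is a constant multiple of $\theta$ plus a combination of the $dy^i$ with coefficients linear in $y$. So admissible $1$-forms and symmetric $2$-tensors can be written as
\begin{align}
\omega&=\omega_i\,dy^i+\omega_0\,\theta,\label{form-1}\\
h&=u\,\bar g+w_\alpha A^\alpha+a_{ij}\,dy^idy^j+b_i\,dy^i\theta+c\,\theta^2.\label{form-2}
\end{align}
Over the interior of $D$, the isotropy representation of $O(p-2)$ consists of two copies of $\R^{p-2}$ and a trivial summand with coframe $dy^i,\theta$. Hence over the interior of $D$, \emph{every} smooth $O(p)$-invariant $\omega$ or $h$ has this form, with unique smooth coefficients. We identify $h$ with $(u,w,a,b,c)$.

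\begin{lem}\label{transport}
For the metric $\bar g$, the following limits hold as $\ep\to0$, in the sense of Lemma \ref{reduction}. We have $\ep\Ric\to\bar g$, and $\ep\Delta f\to-\cN f$ for functions $f(y)$. Moreover,
\begin{align*}
\ep(\Delta\omega+\Ric(\omega))&\to\big((1-\cN)\omega_i\big)dy^i-(\cN\omega_0)\theta,\\
\ep\Delta_Lh+2h&\to Th,
\end{align*}
where
\begin{align}\label{T}
Th=\big((2-\cN)u,~(2-\cN)w,~-\cN a,~-(1+\cN)b,~-(2+\cN)c\big).
\end{align}
\end{lem}

\begin{proof}
At a point of $Z^{30}$, let $e$ run over an orthonormal basis of the $31$st coordinate line. The limit of $\ep\Delta$ is the average of $\nabla^2_{e,e}$ over these two vectors.

Let $X(s)$ be the geodesic with $X'(0)=e$. Let $v(s)$ be parallel along it, with $v(0)=v\in TZ^{30}$. Since $\tr\,\sigma_\alpha=0$, (\ref{second}) shows that the average of $X''(0)={\rm II}(e,e)$ is $-X$. Also $v'(0)={\rm II}(e,v)=0$. By the Codazzi equation,
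$$v''(0)=(\nabla_e{\rm II})(e,v)=(\nabla_v{\rm II})(e,e).$$
The constant vector $e$ is parallel along $Z^{30}$. So the average of $v''(0)$ is the normal part of the derivative of $-X$ in the direction $v$, which is zero.

It follows that the functions
$$f(y),\quad\theta(v),\quad dy^i(v),\quad\langle v,v\rangle,\quad\langle A_\alpha v,v\rangle$$
of $s$ have vanishing first derivatives at $0$. Their averaged second derivatives are $-\cN f$, $-\theta(v)$, $0$, $0$, $0$. This determines the limit of $\ep\Delta$ on (\ref{form-1}) and (\ref{form-2}).

In (\ref{gauss-1}), only $\tr\,h$ and $\langle h,A_\alpha\rangle$ contain a factor $p$. We have $\ep\,\tr\,h\to u$ and $\ep\langle h,A_\alpha\rangle\to(G^{-1}w)_\alpha$. Thus
$$\ep\Rm(h)\to u\bar g+(G^{-1}w)_\alpha A^\alpha,$$
and in particular $\ep\Ric\to\bar g$. This proves everything except the formula for $w$. The coefficient of $A_\alpha$ in the limit of $\ep\Delta_Lh+2h$ is the $\alpha$-th component of $(2G^{-1}-\cN)(G^{-1}w)$. By (\ref{gram}), $\cN G=2G-2\,{\rm Id}$. Hence this vector equals $G^{-1}(2-\cN)w$.
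\end{proof}

From now on, \emph{invariant} means $\Gamma$-invariant. If $h$ is invariant, then $u$ is an invariant function and $w$ transforms in the same way as $F$. Therefore the quadratic Taylor term of $u$ at $0$ is a multiple of $|y|^2$, that of $w$ is a real multiple of $F$, and $a(0)$ is a multiple of the identity. We denote these three multiples by $\pi_2(h)$, $\pi_1(h)$ and $\pi_3(h)$, respectively. Put
$$\kappa_1=F_\alpha A^\alpha,\qquad\kappa_2=|y|^2\bar g,\qquad\kappa_3=\sum_i(dy^i)^2,$$
and $\pi(h)=\sum_j\pi_j(h)\kappa_j$.

\begin{lem}\label{solve}
We have $T\kappa_j=0$. If $H$ is admissible and invariant and $\pi(H)=0$, then $H=Th$ for an admissible invariant $h$.
\end{lem}

\begin{proof}
The first statement follows from (\ref{T}). For the second, we have to solve equations $(\cN-j)f=f_0$ with $-2\le j\le2$, where $f_0$ has no Taylor term of degree $j$. Divide each Taylor term of degree $i\le2$, $i\ne j$, by $i-j$. For the remainder $f_1=O(|y|^3)$, use
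$$\int_0^1\tau^{-j-1}f_1(\tau y)\,d\tau.$$
The solution is smooth in $(y,t)$. It has the required symmetry on $D$, since $D$ is star-shaped.
\end{proof}

Let $\varphi=\frac12|y|^2$, and let $Y$ be its $\bar g$-gradient. By (\ref{second}),
\begin{align}\label{hessian}
\tfrac12L_Y\bar g=\nabla^2\varphi=\kappa_3-\kappa_2-t\kappa_1.
\end{align}
For an invariant vector field $V$, we put
$$\pi_0(V)=\frac1r\sum_i\partial_i\big(dy^i(V)\big)(0).$$
Along $\Sigma_0$, the forms $dy^i$ are orthonormal and orthogonal to $\theta$. We see that
\begin{align}\label{Y}
\pi_0(Y)=1,\qquad\ep\beta_{\bar g}(\kappa_2)=\ep(2-\nu)Y\to-Y.
\end{align}

We now compute the obstruction.

\begin{lem}\label{obstruction}
The tensor $\Ric(\bar g)-2p\bar g$ is admissible. Its coefficient $u$ equals $r-6$ at $y=0$, and
$$\pi\big(\Ric(\bar g)-2p\bar g\big)=(2-t^2)\nabla^2\varphi-2t(t^2-1)\kappa_1.$$
\end{lem}

\begin{proof}
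We use (\ref{gauss-2}), where $\nu-1-2p=r-4$. First,
$$\tr A_\alpha=-G^{\beta\delta}\langle A_\delta A_\alpha A_\beta X,X\rangle.$$
A product of three matrices $\sigma_\alpha$ is $\pm\sigma_1$ or $\pm\sigma_2$, and $\langle\sigma_\alpha z,z\rangle=-tF_\alpha$ on $Z$. So each inner product above is a quadratic form in $y$. Since $G={\rm Id}+O(|y|^2)$, $\sum_\beta\sigma_\beta\sigma_\alpha\sigma_\beta=0$ and $|\gamma_j|=1$, we get
$$\tr A_\alpha=-t^3F_\alpha+O(|y|^4).$$

Next, let $\eta_{\alpha\delta}$ be the $1$-form $\langle A_\alpha\cdot,A_\delta X\rangle$. The matrices $\sigma_1,\sigma_2$ anticommute, so
\begin{align*}
A_\alpha\circ A^\alpha={}&(\tr\,G^{-1})\bar g+\sum_j\big(t^2G^{-1}(\gamma_j,\gamma_j)-\tr\,G^{-1}\big)|dy_j|^2\\
&-G^{\alpha\beta}G^{\delta\delta'}\eta_{\alpha\delta}\,\eta_{\beta\delta'}.
\end{align*}
The $dy$-coefficients of $\eta_{\alpha\delta}$ vanish at $y=0$. Hence the last term has $u=0$, $w=0$ and $a(0)=0$. By (\ref{gram}),
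$$\tr\,G^{-1}=2-(t^2-2)|y|^2+O(|y|^4).$$
Therefore $u(0)=r-6$, and
$$\pi\big(\Ric(\bar g)-2p\bar g\big)=-t^3\kappa_1+(t^2-2)(\kappa_2-\kappa_3).$$
The lemma follows from (\ref{hessian}).
\end{proof}

\section{Proof of Theorem \ref{main-2}-I}

In this section, we find approximate solutions of the equation
\begin{align}\label{equation}
\cE(g,V,\mu_1,\mu_2):=2g-2\ep\Ric(g)+L_Vg+\mu_1\kappa_1+\mu_2\kappa_2=0
\end{align}
with the side condition $\pi_0(V)=0$, and we estimate its linearization. Here $\mu_1,\mu_2$ are real numbers.

\begin{prop}\label{approx}
For every $K\ge1$, there are
$$\hat g=\bar g+\sum_{j=1}^K\ep^jh_j,\qquad\hat V=\sum_{j=1}^K\ep^jV_j,\qquad\hat\mu_i=\sum_{j=1}^K\ep^j\mu_{ij}(t)\quad(i=1,2),$$
with $h_j,V_j$ admissible and invariant and $\mu_{ij}$ smooth, such that $\pi_0(\hat V)=0$ and
$$E:=\cE(\hat g,\hat V,\hat\mu_1,\hat\mu_2)=O(\ep^{K+1})\quad\text{in }C^\infty(Z^{30}).$$
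The coefficient $u$ of $h_1$ equals $r-6$ at $y=0$, and
\begin{align}\label{mu}
\hat\mu_1=-4\ep t(t^2-1)+O(\ep^2).
\end{align}
\end{prop}

\begin{proof}
Suppose that the terms of order less than $j$ have been chosen so that $\cE=O(\ep^j)$. By Lemmas \ref{reduction} and \ref{closure}, $\cE=\ep^jH+O(\ep^{j+1})$ with $H$ admissible and invariant. For $j=1$, this holds with $H=-2(\Ric(\bar g)-2p\bar g)$.

Let $\beta_0(h)$ be the limit of $\ep\beta_{\bar g}(h)$, which is admissible if $h$ is. We add terms of order $j$, with $V_j=\beta_0(h_j)+c_jY$ for a constant $c_j$. By the linearization of (\ref{deturck}) and Lemma \ref{transport}, $H$ is replaced by
$$H+Th_j+2c_j\nabla^2\varphi+\mu_{1j}\kappa_1+\mu_{2j}\kappa_2.$$
By (\ref{hessian}), there is a unique choice of the three constants for which the last three terms add up to $-\pi(H)$. Lemma \ref{solve} then gives an $h_j$ for which the whole expression vanishes. We may still add a multiple of $\kappa_2$ to $h_j$. By (\ref{Y}), we can do this so that $\pi_0(V_j)=0$.

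This completes the induction. The statements on the terms of order one follow from Lemma \ref{obstruction} and (\ref{T}).
\end{proof}

In the rest of this section and in Section 5, norms, derivatives and curvature refer to $\hat g$ unless another metric is indicated. The integer $K$ will be fixed later, and $p$ is always large depending on $K$. \emph{An exponent $C$ in $p^C$ depends only on $m$ and $q$, and not on $K$.}

On $Z^{31}$, we have $\hat g\to\bar g$ and $\hat V\to0$ smoothly. So by Lemma \ref{reduction} (1), the tensors $\Rm$, $\hat V$, $Y$, $\kappa_j$ and their first eight derivatives are bounded on unit vectors of $Z^p$, independently of $p$ and $K$. Thus their norms are at most $p^C$. In the same way,
\begin{align}\label{error}
\|E\|_5\le p^{C-K}.
\end{align}
Near $y=0$, the coefficients in (\ref{form-1}) and (\ref{form-2}) can be read off from the restriction to $Z^{30}$. Hence their $C^j$-norms, $j\le2$, are bounded by a uniform multiple of $\|\cdot\|_j$. In particular, $\pi_j(h)$ and $\pi_0(V)$ are bounded by uniform multiples of $\|h\|_2$ and $\|V\|_1$.

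For invariant $h$ and $V$, $\mu\in\R^3$ and $\lambda\in\R$, define
\begin{align*}
\cP h&=\ep\Delta_Lh+2h+L_{\hat V}h,\\
\cD(h,\mu)&=\big(\cP h+\mu_1\kappa_1+\mu_2\kappa_2+\mu_3L_Y\hat g,\\
&\qquad\quad\pi_1(h),~\pi_3(h),~\pi_0(\ep\beta(h))+\mu_3\big),\\
\cD_1(V,\lambda)&=\big(\ep\Delta V+\ep\Ric(V)+\lambda\ep\beta(\kappa_2),~\pi_0(V)\big).
\end{align*}
The norm $\|\cdot\|_j$ of such a tuple is the sum of the norm of its tensor entry and the absolute values of its other entries.

\begin{prop}\label{linear}
For all large $p$ and all smooth invariant $h$ and $V$,
\begin{align}
\|(h,\mu)\|_0&\le p^C\|\cD(h,\mu)\|_1,\label{linear-1}\\
\|(V,\lambda)\|_0&\le p^C\|\cD_1(V,\lambda)\|_1.\label{linear-2}
\end{align}
\end{prop}

\begin{proof}
Put $x=y/\sqrt\ep$, and let $|h|_\op$ be the largest absolute value of an eigenvalue of $h$. We divide the proof into three steps.

\emph{Step 1: a barrier.} Diagonalizing $h$, we see that
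$$|\Rm(h)|_\op\le\nu\sup|\sec|\cdot|h|_\op.$$
Since $\ep\nu\le2$, it follows that
\begin{align}\label{zero-order}
|\cP h-(\ep\Delta+\nabla_{\hat V})h|_\op\le C_0|h|_\op
\end{align}
on $Z$, where $C_0$ is independent of $p$ and $K$. Let $M=C_0+1$, and put
$$\rho=(1+|x|^2)^M,\qquad\|h\|_*=\sup_Z\rho^{-1}|h|_\op.$$
By Lemmas \ref{reduction} and \ref{transport}, $(\ep\Delta+\nabla_{\hat V})y^i=-y^i+O(\ep)$ on all of $Z$. The functions $\hat g^{ij}=\langle dy^i,dy^j\rangle$ are bounded. Hence there is an $R$ such that
\begin{align*}
(\ep\Delta+\nabla_{\hat V})\rho&=\hat g^{ij}\frac{\partial^2\rho}{\partial x^i\partial x^j}-\big(x^i+O(\sqrt\ep)\big)\frac{\partial\rho}{\partial x^i}\\
&\le-(C_0+1)\rho,\quad\text{if }|x|\ge R.
\end{align*}

Suppose that $\|h\|_*$ is attained at a point with $|x|\ge R$. Replacing $h$ by $-h$ if necessary, choose a unit vector $e$ there with $h(e,e)=\|h\|_*\rho$. Extend $e$ by parallel transport along radial geodesics. Then $h(e,e)-\|h\|_*\rho$ has a local maximum at this point. By (\ref{zero-order}), $(\cP h)(e,e)\le-\|h\|_*\rho$ there. Thus in all cases,
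\begin{align}\label{outer}
\|h\|_*\le\|\cP h\|_*+\sup_{|x|\le R}|h|_\op.
\end{align}

\emph{Step 2: proof of (\ref{linear-1}).} Put
$$\tilde\kappa_1=\kappa_1/\ep,\qquad\tilde\kappa_2=\kappa_2/\ep,\qquad\tilde\kappa_3=\tfrac12L_Y\hat g+\kappa_2+t\kappa_1.$$
By (\ref{hessian}), $\tilde\kappa_3=\kappa_3+O(\ep)$. The norms $\|\tilde\kappa_j\|_*$ are bounded. Write
$$\mu_1\kappa_1+\mu_2\kappa_2+\mu_3L_Y\hat g=\sum_j\lambda_j\tilde\kappa_j,$$
so that $\lambda_3=2\mu_3$ and $|\mu|\le p^C\sum_j|\lambda_j|$. We claim that for large $p$, the quantity $\|h\|_*+\sum_j|\lambda_j|$ is bounded by $\|\cD(h,\mu)\|_1$ times a constant independent of $p$. This implies (\ref{linear-1}), because $\rho\le(1+2p)^M$ and $|h|\le\sqrt\nu\,|h|_\op$.

If the claim fails, there is a sequence with $p\to\infty$, with $t$ and $\lambda_j$ convergent, and with
\begin{align}\label{sequence}
\|h\|_*+\sum_j|\lambda_j|=1,\qquad\|\cD(h,\mu)\|_1\to0.
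\end{align}
By Lemmas \ref{reduction} and \ref{transport}, on a fixed neighborhood of $y=0$, the operator $\cP$ acts on $(u,w,a,b,c)$ as
$$\ep\hat g^{ij}\partial_i\partial_j+T+\ep P.$$
Here $P$ is a first order operator in $y$ whose coefficients are bounded with all derivatives, and $\hat g^{ij}(0)\to\delta^{ij}$. In the variable $x$, this is a uniformly elliptic system with scalar principal part. The term $\ep P$ tends to zero, and $\cN$ keeps its form. By interior Schauder estimates in $\R^r$, a subsequence of the coefficients converges in $C^2_{\rm loc}$. The limit has polynomial growth, has the same symmetries, and satisfies
\begin{gather*}
(\cH+2)u=-\lambda_2|x|^2,\qquad(\cH+2)w=-\lambda_1F(x),\qquad\cH a=-\lambda_3{\rm Id},\\
(\cH-1)b=0,\qquad(\cH-2)c=0.
\end{gather*}
The functions $|x|^2-r$ and $F_\alpha(x)$ are Hermite polynomials of degree $2$. By Lemma \ref{hermite}, all the limits $\lambda_j$ vanish and $b=c=0$. By the same lemma and the symmetry,
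$$w=s_1F(x),\qquad u=s_2(|x|^2-r),\qquad a=s_3{\rm Id}$$
for some constants $s_j$.

Since $\ep\pi_1(h)\to s_1$ and $\pi_3(h)\to s_3$, we get $s_1=s_3=0$. To find $s_2$, note that near $y=0$,
$$\ep\beta(h)=-\tfrac12du+\ep B_1\,\partial h+B_0\,h.$$
Here $\partial h$ denotes the first $y$-derivatives of the coefficients, and the matrices $B_0,B_1$ are bounded with all derivatives. Indeed, the derivative terms of ${\rm div}\,h$ have bounded coefficients, and $\ep\,\tr\,h=u+O(\ep)h$. Passing to the variable $x$, we obtain
$$\ep\big(\pi_0(\ep\beta(h))+\mu_3\big)\to-\frac1{2r}\Delta_xu(0)=-s_2.$$
Hence $s_2=0$. Thus $h\to0$ uniformly on $\{|x|\le R\}$. Also $\|\cP h\|_*\to0$, since $\lambda_j\to0$. By (\ref{outer}), $\|h\|_*\to0$, which contradicts (\ref{sequence}).

\emph{Step 3: proof of (\ref{linear-2}).} Let $\omega$ be the $1$-form dual to $V$. Step 1 applies to $\ep(\Delta+\Ric)$, with $\omega(e)$ in place of $h(e,e)$. Put $\tilde\lambda=\sqrt\ep\lambda$. By (\ref{Y}),
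$$\lambda\ep\beta(\kappa_2)=-\tilde\lambda\big(x^i\,dy^i+O(\sqrt\ep)\big).$$
As in Step 2, it suffices to rule out a sequence with $\|\omega\|_*+|\tilde\lambda|=1$ and $\|\cD_1(V,\lambda)\|_1\to0$. The coefficients (\ref{form-1}) converge along a subsequence to a solution of polynomial growth of
$$(\cH+1)\omega_i=\tilde\lambda x^i,\qquad\cH\omega_0=0.$$
By Lemma \ref{hermite} and the symmetry, $\tilde\lambda=0$, $\omega_i=sx^i$, and $\omega_0$ is constant. The last generator of $\Gamma$ reverses the sign of $\theta$, so $\omega_0=0$. Finally, $s=\lim\sqrt\ep\,\pi_0(V)=0$. The analogue of (\ref{outer}) gives a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main-2}-II}

We now solve (\ref{equation}) exactly, and then remove the terms $\mu_1$, $\mu_2$ and $V$.

\begin{prop}\label{exact}
Let $B$ be sufficiently large, and let $K$ be sufficiently large depending on $B$. Then for all large $p$ and all $t\in I$, there is a smooth invariant solution $(g,V,\mu_1',\mu_2')$ of (\ref{equation}) with $\pi_0(V)=0$ and
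\begin{align}\label{close}
\|g-\hat g\|_5+|\mu_1'-\hat\mu_1|\le p^{-B}.
\end{align}
Moreover, $\mu_1'$ is a continuous function of $t$.
\end{prop}

\begin{proof}
For $\chi=(h,\mu)$ with $h$ invariant and $\mu\in\R^3$, put
$$g=\hat g+h,\qquad V=\hat V+\ep W(g)+\mu_3Y,$$
and
$$\Phi(\chi)=\big(\cE(g,V,\hat\mu_1+\mu_1,\hat\mu_2+\mu_2),~\pi_1(h),~\pi_3(h),~\pi_0(V)\big).$$
Then $\Phi(0)=(E,0,0,0)$ and $d\Phi_0=\cD$. We consider the equations
\begin{align}\label{path}
\Phi(\chi)=(1-s)\Phi(0),\qquad s\in[0,1],\qquad\|\chi\|_5\le p^{-B}.
\end{align}
Their solutions are smooth by elliptic regularity.

By (\ref{deturck}), the tensor entry of $\Phi(\chi)-\Phi(0)$ is $\ep g^{ab}\nabla_a\nabla_bh$ plus a bounded number of lower order terms. Each is a contraction of a bounded number of factors
$$g^{-1},~h,~\nabla h,~\mu,~\Rm,~\hat V,~\nabla\hat V,~Y,~\nabla Y,~\kappa_1,~\kappa_2,$$
and contains at least one of $h,\nabla h,\mu$. The norm of any such contraction is at most $p^C$ times the product of the norms of its factors. In particular, for $\|\chi\|_3\le\frac12$,
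\begin{align}\label{quadratic}
\|(d\Phi_\chi-\cD)\chi'\|_1\le p^C\|\chi\|_3\|\chi'\|_3.
\end{align}

\emph{A priori estimate.} Let $\chi$ solve (\ref{path}). Differentiate the equation $j\le5$ times and commute derivatives. A derivative of $h$ of order $6$ occurs at most once in each lower order term, and $\|h\|_5\le\frac12$. Hence
$$|g^{ab}\nabla_a\nabla_b\nabla^jh|\le p^C\Big(|\mu|+s\|E\|_5+\sum_{i\le j+1}|\nabla^ih|\Big).$$
By Lemma \ref{bernstein}, $\|\chi\|_5\le p^C(\|\chi\|_0+s\|E\|_5)$. By (\ref{linear-1}) and (\ref{quadratic}), we have $\|\chi\|_0\le p^C(s\|E\|_1+\|\chi\|_3^2)$. If $B$ is large, the quadratic term can be absorbed. Then by (\ref{error}),
\begin{align}\label{apriori}
\|\chi\|_5\le s\,p^{C-K}\le\tfrac12s\,p^{-B},
\end{align}
provided that $K$ is large. Here we use that $C$ is independent of $K$.

\emph{Invertibility.} Let $\chi$ solve (\ref{path}), and suppose that $d\Phi_\chi\chi'=0$. This is a linear equation with principal part $\ep g^{ab}\nabla_a\nabla_b$, whose coefficients involve at most two derivatives of $h$. Lemma \ref{bernstein} with $j=3$ gives $\|\chi'\|_3\le p^C\|\chi'\|_0$. By (\ref{linear-1}) and (\ref{quadratic}), we have $\|\chi'\|_0\le p^{C-B}\|\chi'\|_3$. Thus $\chi'=0$ if $B$ is large. On invariant tensors,
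$$d\Phi_\chi:C^{5,1/2}\times\R^3\to C^{3,1/2}\times\R^3$$
is Fredholm of index zero. Hence it is invertible.

Now fix $p$. Identify $Z_t^p$ equivariantly with $Z_1^p$ by the map $(y,z)\mapsto(\sqrt t\,y,z)$ followed by radial projection. The set of triples $(s,t,\chi)$ satisfying (\ref{path}) is compact, by Schauder estimates. By (\ref{apriori}) and the implicit function theorem, its projection to $[0,1]\times I$ is a local homeomorphism, and hence a covering map. By (\ref{apriori}), the fibre over $(0,t)$ is $\{0\}$. So the projection is a homeomorphism. The solutions with $s=1$ and $\mu_i'=\hat\mu_i+\mu_i$ have the required properties.
\end{proof}

\begin{lem}\label{einstein}
Let $B$ be sufficiently large. If a solution in Proposition \ref{exact} has $\mu_1'=0$, then $V=0$ and $\mu_2'=0$.
\end{lem}

\begin{proof}
Apply $\ep\beta_g$ to (\ref{equation}). By (\ref{bianchi}),
\begin{align}\label{V}
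\ep\Delta_gV+\ep\Ric_g(V)+\mu_2'\ep\beta_g(\kappa_2)=0.
\end{align}
This equation is linear in $(V,\mu_2')$. Written with the connection of $\hat g$, it has principal part $\ep g^{ab}\nabla_a\nabla_b$, and its coefficients involve at most two derivatives of $h=g-\hat g$. By Lemma \ref{bernstein} and (\ref{close}),
$$\|(V,\mu_2')\|_3\le p^C\|(V,\mu_2')\|_0.$$
The left side of (\ref{V}) differs from the first entry of $\cD_1(V,\mu_2')$ by terms containing a factor $h$, $\nabla h$ or $\nabla^2h$. Since $\pi_0(V)=0$, it follows from (\ref{linear-2}) and (\ref{close}) that
$$\|(V,\mu_2')\|_0\le p^{C-B}\|(V,\mu_2')\|_3.$$
For large $B$, the two inequalities imply $(V,\mu_2')=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
Fix $B\ge2$, and then $K$, so that Proposition \ref{exact} and Lemma \ref{einstein} hold. By (\ref{mu}) and (\ref{close}),
$$\mu_1'(t)=-4\ep t(t^2-1)+O(\ep^2),\qquad t\in I.$$
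For large $p$, this continuous function is positive at $t=\frac12$ and negative at $t=\frac32$. So it vanishes at some $t$, and $t=1+O(\ep)$. For this $t$, Lemma \ref{einstein} reduces (\ref{equation}) to $\Ric(g)=2p\,g$.

By (\ref{close}), $g-\bar g=O(\ep)$ in $C^2(Z^{30})$. The bounds for $g$ and its sectional curvature now follow from Lemma \ref{reduction} (1).
\end{proof}

\section{Proofs of Theorem \ref{main} and Theorem \ref{volume}}

\begin{proof}[Proof of Theorem \ref{main}]
For $m=1$, take a product metric. For $m=2\ell+1\ge3$, let $q=d+1$ and $p=n+1-\ell q$. The manifold $Z_t^p$ is diffeomorphic to $Z_1^p$. By Theorem \ref{topology} with all $n_j=q$, it is diffeomorphic to
$$\#_m\big(\Sph^{\ell q+p-1}\times\Sph^{(\ell+1)q+p-2}\big)=\#_m(\Sph^n\times\Sph^{n+d}).$$
If $n$ is large, then so is $p$, and Theorem \ref{main-2} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
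The map $z\mapsto S$ pushes the Lebesgue measure of $\CC^p$ forward to a constant multiple of $(\det S)^{(p-3)/2}dS$. The Jacobian of the three equations defining $Z$ is $8\sqrt{\det G}$. By the co-area formula and (\ref{S}), the volume measure of $\bar g$ projects to the measure
$$\vol(\Sigma_0)\sqrt{\det G}\,\big((1-|y|^2)^2-t^2|F|^2\big)^{\frac{p-3}2}dy$$
on $D$. Since $\Sigma_0$ is the link of a complex cone of degree $2$, we have $\vol(\Sigma_0)=2\vol(\Sph^{2p-3}(1))$. By Laplace's method, this measure concentrates at $y=0$ as $p\to\infty$, and
$$\vol(Z,\bar g)\sim2\vol(\Sph^{2p-3}(1))(\pi/p)^{r/2}\sim2\vol(\Sph^\nu(1)).$$

By (\ref{close}), $|g-\bar g-\ep h_1|_\op=O(\ep^2)$. Let $u_1$ be the coefficient $u$ of $h_1$. Then, uniformly on $Z$,
$$\frac{d\vol_g}{d\vol_{\bar g}}=\exp\Big(\frac\ep2\tr_{\bar g}h_1+O(\nu\ep^2)\Big)=\exp\Big(\frac{u_1(y)}2+O(\ep)\Big).$$
By Proposition \ref{approx}, $u_1(0)=r-6$. Finally, passing to $g'=\frac{2p}{\nu-1}g$ multiplies the volume by
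$$\Big(\frac{2p}{2p+r-4}\Big)^{\nu/2}\to{\rm e}^{-(r-4)/2}.$$
Hence the limit is $2\,{\rm e}^{(r-6)/2}\,{\rm e}^{-(r-4)/2}=2/{\rm e}$.
\end{proof}

\subsection{Further remarks}

By Theorem \ref{volume}, the Betti numbers of an Einstein manifold with $\Ric=(\nu-1)g$ and $\vol\ge0.73\,\vol(\Sph^\nu(1))$ admit no bound independent of $\nu$.

Our proof does not give an explicit $n_0$, because Proposition \ref{linear} is proved by contradiction. It says nothing about small dimensions, such as the case of $\#_m(\Sph^3\times\Sph^3)$. It also leaves open the case of an even number of summands. For even $m$, the matrix $G$ degenerates at some points, and $Z_t^p$ is singular there.

\begin{thebibliography}{EST}
\small

\bibitem[Be]{Be} Besse, A.L., \textit{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem[Bi]{Bi} Biquard, O., \textit{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math., \textbf{192} (2013), 197-252.

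\bibitem[Bo]{Bo} B\"ohm, C., \textit{Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces}, Invent. Math., \textbf{134} (1998), 145-176.

\bibitem[BG]{BG} Boyer, C.P. and Galicki, K., \textit{Sasakian geometry}, Oxford Univ. Press, Oxford, 2008.

\bibitem[Br]{Br} Brendle, S., \textit{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math., \textbf{194} (2013), 731-764.

\bibitem[CR]{CR} Cao-Labora, G. and Rodr\'iguez-V\'azquez, A., \textit{Inhomogeneous Einstein metrics on complex projective spaces}, arXiv:2608.16880.

\bibitem[DZ]{DZ} Deng, Y.X. and Zhu, X.H., \textit{Higher dimensional steady Ricci solitons with linear curvature decay}, J. Eur. Math. Soc., \textbf{22} (2020), 4097-4120.

\bibitem[De]{De} DeTurck, D., \textit{Deforming metrics in the direction of their Ricci tensors}, J. Diff. Geom., \textbf{18} (1983), 157-162.

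\bibitem[ES]{ES} Emparan, R. and Suzuki, R., \textit{Topology-changing horizons at large $D$ as Ricci flows}, J. High Energy Phys. (2019), no. 7, 094.

\bibitem[EST]{EST} Emparan, R., Suzuki, R. and Tanabe, K., \textit{The large $D$ limit of General Relativity}, J. High Energy Phys. (2013), no. 6, 009.

\bibitem[GL]{GL} G\'omez Guti\'errez, V. and L\'opez de Medrano, S., \textit{Topology of the intersections of quadrics II}, Bol. Soc. Mat. Mex., \textbf{20} (2014), 237-255.

\bibitem[GH]{GH} Grove, K. and Halperin, S., \textit{Dupin hypersurfaces, group actions and the double mapping cylinder}, J. Diff. Geom., \textbf{26} (1987), 429-459.

\bibitem[Ko]{Ko} Koll\'ar, J., \textit{Einstein metrics on connected sums of $S^2\times S^3$}, J. Diff. Geom., \textbf{75} (2007), 259-272.

\bibitem[LM]{LM} L\'opez de Medrano, S., \textit{Topology of the intersection of quadrics in $\R^n$}, Lecture Notes in Math., \textbf{1370}, Springer, 1989, 280-292.

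\bibitem[NW]{NW} Nienhaus, J. and Wink, M., \textit{Einstein metrics on the ten-sphere}, arXiv:2303.04832.

\bibitem[Pe]{Pe} Perelman, G., \textit{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[SY]{SY} Sha, J.P. and Yang, D.G., \textit{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Diff. Geom., \textbf{33} (1991), 127-137.

\bibitem[Sh]{Sh} Shi, W.X., \textit{Deforming the metric on complete Riemannian manifolds}, J. Diff. Geom., \textbf{30} (1989), 223-301.

\bibitem[Si]{Si} Siffert, A., \textit{Detecting Einstein metrics on products of spheres}, arXiv:2610.00066.

\bibitem[Wa]{Wa} Wang, Q.S., \textit{Doubly warped product Einstein metrics on spheres}, arXiv:2606.05519.

\end{thebibliography}
\end{document}
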